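# Critical temperature of the order induced by random fields in the two-dimensional Heisenberg model

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the classical Heisenberg model on the square lattice with weak random fields distributed isotropically in a plane of spin space. We prove that the critical temperature of long-range order along the normal to this plane lies between two constant multiples of $1/\ln(1/\varepsilon)$. Here $\varepsilon$ is the root-mean-square field per site, in units of the exchange integral. This confirms, up to a numerical factor, the estimate of Berzin, Morosov and Sigov. The lower bound rests on a Harnack inequality that carries the infrared bound over to regions with disordered surroundings. The upper bound rests on a scale-by-scale estimate of the spin stiffness.

## 1. Introduction

A two-dimensional ferromagnet with continuous symmetry has no long-range order at positive temperature [1]. For three-component spins the correlations decay exponentially, as predicted in [2] and proved recently in [3–5]. A weak easy-axis anisotropy $K$ restores order. With the exchange integral set to one, the expected transition temperature is $T_c\approx4\pi/\ln(1/K)$ [6].

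Random fields confined to a subspace act as such an anisotropy [7]. For the Heisenberg model with coplanar fields, Berzin, Morosov and Sigov [8] estimated that

$$K\approx\frac{\varepsilon^2\Lambda}{2\pi},\qquad T_c\approx\frac{2\pi}{\Lambda},\qquad \Lambda=\ln\frac1\varepsilon ,\tag{1}$$

provided the anisotropy prevails over the Imry–Ma fluctuations [9]. Their argument is heuristic. The closest rigorous result is that of Crawford and Ruszel [10], who extended earlier work of Crawford [11]. They proved order in the two-dimensional *X-Y* model at temperatures below roughly $\varepsilon^2$.

At the temperature (1), the anisotropy energy per spin is exponentially smaller than $T$, so a comparison of ground-state energies is not enough. The fields also destroy reflection positivity. In the other direction, the explicit bound on the correlation radius of three-component spins extracted from [3] in [12] is $\exp(C/T^2)$. It would give only $T_c\le C\Lambda^{-1/2}$.

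Here we prove that $c/\Lambda\le T_c\le C/\Lambda$. Sections 3–5 treat the defect-free model, Section 6 derives the induced anisotropy, and Section 7 contains the theorem.

## 2. System of classical spins

Unit vectors $s_x\in\mathbb R^3$ on a square torus of side $N$ have the energy

$$W=-\sum_{\langle xy\rangle}s_x\cdot s_y-\sum_x h_x\cdot s_x .$$

The Gibbs measure at $\beta=1/T$ is $\mu_h$, and $\mathbb E$ is the average over the fields. The $h_x$ are independent and identically distributed. They lie in the plane $e_3^\perp$, their law is invariant under rotations of this plane, and

$$\mathbb E|h|^2=2\varepsilon^2,\qquad \mathbb E\,|h|^2e^{\Lambda^2|h|}\le6\varepsilon^2 .\tag{2}$$

Weak Gaussian fields satisfy (2). So do the defects of [8], with any concentration $x_d\le1$ and field modulus $h_0\le\Lambda^{-2}$; then $\varepsilon^2=x_dh_0^2/2$. The letters $c,C$ denote positive absolute constants.

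Fix an axis $a$ and put $r_x=|s_x^a|$. Given $r$, the signs of $s^a$ form an Ising model with couplings $\beta r_xr_y$. The other two components form an independent *X-Y* model with couplings $\beta(1-r_x^2)^{1/2}(1-r_y^2)^{1/2}$. Open a *bond* on the edge $xy$ with probability $(1-e^{-2\beta s_x^as_y^a})_+$. Given $r$, the bonds form a Fortuin–Kasteleyn (FK) model, and each cluster has a constant sign.

An *$a$-neutral* boundary condition $\tau$ fixes, on the boundary, the other two components, the moduli $r$, and a partition of the sites. The signs of $s^a$ are constant on each class of the partition and are summed over. The defect-free measure in a region $D$ is then $\mu_D^\tau$.

The *$a$-data outside $D$* are the other two components and $r$ outside $D$, together with the bonds on edges not touching $D$. Conditioning on these data produces an $a$-neutral condition, provided all additional weights outside $D$ depend only on them. For $a=3$ the random fields are such weights. When no axis is named, $a=3$.

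We use four standard facts.

**(F1)** [13] Decrease the moduli of the couplings and fields of an Ising or *X-Y* ferromagnet, and give them arbitrary signs or phases. Then each $\langle\prod\sigma_x\rangle$, or each $\langle\cos(\theta_x-\theta_y-\gamma)\rangle$, is at most its ferromagnetic value with $\gamma=0$. Hence the ratio of the new partition function to the old one decreases with every shared coupling and with the length of every spin.

**(F2)** [14] If the Ising and *X-Y* parts are both ferromagnetic, the pair ($r$, bonds) is positively associated. Single-site weights depending on $r_x$ are allowed. The same holds for the analogous decomposition of an *X-Y* model into two Ising models.

**(F3)** For $a$-neutral $\tau$ and $c\ne a$, the pair ($r$, bonds) under $\mu_D^\tau$ stochastically dominates that under $\mu_D^{e_c}$. This remains true with common single-site weights, and with additional increasing weights in $\mu^\tau_D$. Indeed, the relative density of $r$ is increasing by (F1), so (F2) applies, and the FK model increases with $r$ and with the wiring.

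**(F4)** [15] Let $\mu_{\mathbb T}$ be the defect-free measure on a torus of even side. If $\sum f_x=0$, then

$$\mu_{\mathbb T}\big(e^{\sum f_x\cdot s_x}\big)\le e^{(f,(-\Delta)^{-1}f)/2\beta}.$$

Finally, let $G$ be the Neumann or Dirichlet Green function of a square of side $\ell$. The eigenfunction expansion gives

$$\|G\|\le\tfrac14\ell^2,\quad G(x,x)\le C\ln\ell,\quad\sum_yG(x,y)^2\le C\ell^2,\quad\ell^{-2}\operatorname{tr}G=\frac{\ln\ell}{2\pi}+O(1).\tag{3}$$

## 3. Defect-free Heisenberg model with neutral boundary conditions

We bound the influence of the boundary by an extremal cross-ratio of partition functions. The surface tension plays this role for the random-field Ising model in [16].

Let two sets $U,V$ be separated by a layer, and let $\mathcal C=\sum(\nabla f)^2$ for some $f$ equal to 0 on $U$ and 1 on $V$. Let $Z(\tau,u)$ be the partition function with condition $\tau$ on $U$ and constant spin $u$ on $V$. Rotating the spins about a fixed axis by the angles $\pm\gamma f$ gives the Mermin–Wagner inequality [1]

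$$Z(\tau,R_\gamma u)\,Z(\tau,R_{-\gamma}u)\ge Z(\tau,u)^2e^{-\beta\gamma^2\mathcal C}.$$

Applying it at the maximizing $u$, we obtain for all $u,u'$

$$Z(\tau,u)\le e^{\pi^2\beta\mathcal C}Z(\tau,u').\tag{4}$$

The same holds for an *X-Y* model with couplings at most $\beta$.

A *signed profile* $O$ on $V$ prescribes $s^a$ there. An *unsigned profile* prescribes $r$ and the bonds. In both cases the *X-Y* angles on $V$ are integrated out. The constant $e_c$, $c\neq a$, is the limiting case of $r=0$ with an infinite field.

**Lemma 1.** *Let $\tau$ be $a$-neutral and put $\Phi(O)=Z(\tau,O)/Z(e_c,O)$. Then $\Phi(O)\le\Phi(e_a)\le e^{2\pi^2\beta\mathcal C}\Phi(e_c)$ for every profile, and $\Phi(O)\ge\Phi(e_c)$ for every unsigned profile.*

*Proof.* Write $\Phi(O)=E_O[\phi_O(r)]$, where $E_O$ is the law of $r$ in the layer under the conditions $(e_c,O)$. The function $\phi_O$ is the product of an Ising and an *X-Y* ratio of partition functions.

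Up to a constant, the Ising ratio is the expectation of $\prod\cosh(\beta\sum r_xr_y\sigma_y)$. The product runs over the classes of $\tau$, and the sum over the edges leaving a class. This is a combination of Ising correlations with nonnegative coefficients. The *X-Y* ratio decreases with the planar spin lengths and with the couplings on $V$.

By (F1), therefore, $\phi_{e_a}$ and $\phi_{e_c}$ increase with $r$. Also $\phi_O\le\phi_{e_a}$ always, and $\phi_O\ge\phi_{e_c}$ for unsigned $O$.

Again by (F1), the density of $E_O$ relative to $E_{e_a}$ is decreasing. For unsigned $O$, its density relative to $E_{e_c}$ is increasing. Now (F2) gives both comparisons for $\Phi(O)$. The remaining inequality is (4), used twice. ∎

**Proposition 1.** *Let $B$ be a square of side $R$, and $B^0$ the concentric square at distance $d\ge20$ from its complement. Let $\tau$ be 3-neutral, and let the even torus $\mathbb T$ contain $B$ with a margin. For each $a=1,2,3$ and each event $E$ depending only on $s^a$ in $B^0$,*

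$$\mu_B^\tau(E)\le e^{C\beta R/d}\mu_{\mathbb T}(E).\tag{5}$$

*Moreover, the laws of ($r$, bonds) in $B^0$ under any two 3-neutral conditions agree within the same factor.*

*Proof.* All layers below have $\mathcal C\le CR/d$. Let $a,b,c$ be distinct axes.

First suppose that $\tau$ is $a$-neutral, and take $U=B^c$, $V=B^0$. The law of the profile $O$ under $\tau$ has density proportional to $\Phi(O)$ relative to its law under $e_c$. The normalizing constant is an average of $\Phi$ over unsigned profiles. Lemma 1 therefore gives the last assertion, and also $\mu_B^\tau(E)\le e^{C\beta R/d}\mu_B^{e_c}(E)$.

Next exchange the two sides and use the axis $b$. Take $U=B^0$, whose $b$-data $\tau'$ form a $b$-neutral condition and determine $E$. Take for $V$ the rest of the torus outside $B$, with an unsigned profile $O$. By Lemma 1, the ratio $Z(\tau',O)/Z(\tau',e_c)$ varies with $\tau'$ by at most a factor $e^{C\beta R/d}$. Averaging over $O$ gives $\mu_B^{e_c}(E)\le e^{C\beta R/d}\mu_{\mathbb T}(E)$. This proves (5) for $a$-neutral $\tau$, in particular for $a=3$.

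Now let $a=1$; the case $a=2$ is identical. Take a square $B'$ halfway between $B^0$ and $B$. Condition on $s^2$ everywhere and on the 3-data in $B'$. In $B\setminus B'$ the pair $(s^1,s^3)$ is then an *X-Y* model with couplings at most $\beta$. On its boundary the signs of $s^1$ are fixed and those of $s^3$ are neutral.

Compare it with the same model with all boundary spins turned along $e_1$. By (F1), the relative density of $|s^1|$ is decreasing. Given $|s^1|$, the 1-bonds form a wired FK model with weaker boundary couplings, conditioned on the decreasing event that opposite signs are not connected.

Let $F$ be the event that no path of 1-bonds crosses $B\setminus B'$. By (F2), its conditional probability is at least its value under the $e_1$ conditions. That value is $Z(e_1,-e_1)/Z(e_1,e_1)\ge e^{-C\beta R/d}$, by (4). Hence

$$\mu_B^\tau(E)\le e^{C\beta R/d}\mu_B^\tau(E\cap F).$$

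Let $B''$ be $B'$ without its outermost sites. On $F$, the 1-clusters meeting $B'$ miss the boundary of $B$. The 1-data outside $B''$ therefore induce a 1-neutral condition, and the case already proved applies in $B''$. ∎

## 4. Correlation radius of the defect-free Heisenberg model

We need the correlation radius to be at most $e^{C\beta}$. The use of non-commuting rotations comes from [3], the iteration of a stiffness from the treatment of the $O(4)$ model in [17], and the monotonicity under subdivision from [5]. In this section $\beta\ge2$. For smaller $\beta$, read 2 for $\beta$ in all bounds.

The lines $x_1\in n\mathbb Z$, $x_2\in n\mathbb Z$, $x_1-x_2\in n\mathbb Z$ cut the lattice into triangular cells $Q$ of side $n$. An edge on a common side is split into two edges with half the coupling. With these weights, let $D_Q(\alpha)=\sum(\nabla\alpha)^2$, and let $F_Q(\tau)=\ln Z_Q(\tau)$ for boundary spins $\tau$.

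For $\omega:Q\to\mathbb R^3$, let $e^\omega$ rotate each spin by the vector $\omega_x$. Let $X_\omega$ be the derivative along $e^{t\omega}\tau$, and put $X^a_\alpha=X_{\alpha e_a}$. With $e_{abc}$ the antisymmetric symbol,

$$[X^a_\alpha,X^b_\gamma]=-e_{abc}X^c_{\alpha\gamma},\qquad X^a_{\rm const}F_Q=0.\tag{6}$$

Define the stiffness $\rho_n\le\beta$ as the maximum of $-(X^3_\alpha)^2F_Q(e_1)/D_Q(\alpha)$ over nonconstant affine $\alpha$.

**Proposition 2.** *For every $\delta>0$ there is $C_\delta$ such that $\rho_n\le\delta$ for some $n\le e^{C_\delta\beta}$.*

*Proof.* Let $\langle\cdot\rangle$ and $\|\cdot\|_p$ refer to a large triangle with boundary condition $e_1$. We first collect three estimates for its cells.

*(i) The diamagnetic inequality* (cf. [18]). Inserting rotation matrices on the edges cannot increase the partition function. To see this, expand the exponential and integrate each spin into a positive sum over pairings. The result is a positive combination of products of traces and of matrix elements $e_1\cdot Ue_1$, each largest in modulus at the identity. Thus, for any fields $\omega_Q$,

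$$\Big\langle e^{\sum_Q[F_Q(e^{\omega_Q}\tau)-F_Q(\tau)]}\Big\rangle\le1,\qquad\Big\|\sum_QX_{\omega_Q}F_Q\Big\|_2^2\le-\sum_Q\langle X_{\omega_Q}^2F_Q\rangle.\tag{7}$$

*(ii) Bounds in terms of $\beta$.* For the current $I(b)=\beta\sum s_x\cdot(b_{xy}\times s_y)$ with $|b_{xy}|\le1$, the same inequality gives $\langle e^{I(b)}\rangle\le e^{\beta\sum|b_{xy}|^2}$. Put $|\omega|_*=\max|\omega|+n\max|\nabla\omega|$ and $R_x=e^{t\omega_x}$. Then

$$F_Q(e^{t\omega}\tau)-F_Q(\tau)=\ln\langle e^{H(t)}|\tau\rangle,\qquad H(t)=\beta\sum s_x\cdot(R_x^TR_y-1)s_y .$$

The antisymmetric part of the matrix gives a current. Its symmetric part is $-\frac12(R_x-R_y)^T(R_x-R_y)$. So if $\lambda=\beta|\omega|_*^2\le c$ and $|t|\le1$, then $\|e^{\pm H}\|_p\le C$ and $\|\partial_t^kH\|_p\le C\lambda^{k/2}$ for $1\le k\le3$ and any fixed $p$. The Hölder and Jensen inequalities, polarization and (6) yield

$$\Big\|\sum_QX_{\omega_Q}F_Q\Big\|_2^2\le C\beta\sum_Q|\omega_Q|_*^2,\quad\|X_\omega X_{\tilde\omega}F_Q\|_2\le C\beta|\omega|_*|\tilde\omega|_*,\quad\|\partial_t^3F_Q(e^{t\omega}\tau)\|_2\le C\lambda^{3/2}.\tag{8}$$

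The first two bounds hold without the smallness condition, by homogeneity.

*(iii) Bounds in terms of $\rho_n$.* Given $s^a$, the cell is an *X-Y* model with partition function $z(\theta)$, where $\theta$ denotes the boundary angles. For affine $\alpha$, put

$$\kappa_Q=-\partial_t^2\ln z(t\alpha)|_{t=0}\in[0,\beta D_Q(\alpha)].$$

By (F1), $\kappa_Q$ decreases with $r$.

Ginibre's identity $\cos(A+B)+\cos(A-B)=2\cos A\cos B$ shows that $z(\theta+\theta')z(\theta-\theta')$ is a positive semidefinite kernel. The Cauchy–Schwarz inequality then gives

$$z(\theta+t\alpha)\,z(\theta-t\alpha)\,z(0)^2\ge z(\theta)^2z(t\alpha)^2 .$$

Hence $-\partial_t^2\ln z(\theta+t\alpha)\le\kappa_Q$ for all $\theta$. Integrating over $s^a$, we get $-(X^a_\alpha)^2F_Q\le\bar\kappa_Q:=\langle\kappa_Q|\tau\rangle$.

By (F3), the $\kappa_Q$ are jointly dominated by their values when all cell boundaries are pinned along an axis perpendicular to $e_a$. There they are independent, with means at most $\rho_nD_Q$. Therefore

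$$\langle\bar\kappa_Q\rangle\le\rho_nD_Q,\qquad\Big\|\sum\bar\kappa_Q\Big\|_2\le\rho_n\sum D_Q+\Big(\beta\rho_n\sum D_Q^2\Big)^{1/2}.\tag{9}$$

*One change of scale.* Let a triangle $P$ consist of $m^2$ cells. Let $f$ be affine with $D_P(f)=1$, and put $J^a=\sum_QX^a_fF_Q$. Integrating out the inner cell boundaries gives

$$(X^a_f)^2F_P=\Big\langle\sum_Q(X^a_f)^2F_Q\,\Big|\,\tau_P\Big\rangle+\operatorname{Var}(J^a|\tau_P).\tag{10}$$

With (9), this shows that $\rho_{mn}\le\rho_n$.

Suppose that $\rho_n\le\rho$ with $\delta\le\rho\le\beta$, and take $m=\lceil C_1(\beta/\rho)^2\rceil$ with $C_1$ large. For the rest of this proof, constants may depend on $\delta$. Put

$$t_Q(\alpha,\gamma)=-\sum_a\langle X^a_\alpha X^a_\gamma F_Q\rangle,\qquad t=\sum_Qt_Q(f,f).$$

By (7) and (9), $0\le t_Q(f,f)\le3\rho/m^2$. We claim that

$$t-t_P(f,f)=\|J-\langle J|\tau_P\rangle\|_2^2\ge c\,(t/\rho-3/4)_+^2.\tag{11}$$

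The equality is (10). For the inequality we construct a test vector.

Let $0\le\chi\le1$ be a fixed smooth cutoff, scaled to $P$, which vanishes near $\partial P$ and equals 1 on at least $5/6$ of the cells. Let $\varphi,\psi$ be the piecewise affine interpolations of $\chi\cos f$ and $\chi\sin f$. On each cell write $\varphi=\varphi_0+\varphi'$, where $\varphi_0$ is the value at a chosen vertex, and likewise for $\psi$ and $f$. The primed functions have $|\cdot|_*\le C/m$.

With $\mathcal Z=\prod_QZ_Q$ and summation over repeated axes, set

$$S^c(\varphi,\psi)=e_{abc}X^a_\varphi X^b_\psi\mathcal Z/\mathcal Z,\qquad S=S(\varphi,\psi)-S(\psi,\varphi).$$

Since $\varphi$ and $\psi$ vanish on $\partial P$, we may integrate by parts. In particular $\langle S|\tau_P\rangle=0$.

*The norm of $S$.* Put $\xi^a_\varphi=\sum_QX^a_\varphi F_Q$. By (6),

$$X^a_\varphi X^b_\psi\mathcal Z/\mathcal Z=\xi^a_\varphi\xi^b_\psi-e_{abd}\sum_QX^d_{\varphi_0\psi'}F_Q+\sum_QX^a_{\varphi'}X^b_{\psi'}F_Q .$$

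For $\xi=\xi^a_\varphi$, integration by parts gives

$$\langle\xi^4\rangle=-3\langle\xi^2X^a_\varphi\xi\rangle\le3\Big\langle\xi^2\sum\bar\kappa_Q\Big\rangle .$$

So $\|\xi\|_4^2\le C\rho$ by (9). The second term has norm at most $C\sqrt\rho$, by (7) and (9).

For the third term, take $\omega=\varphi'e_a\pm\psi'e_b$. Apply the first inequality in (7) to both $\rho^{-1/2}\omega$ and $-\rho^{-1/2}\omega$. The positive part of the sum of the two exponents is bounded in $L^2$. By (8), this sum equals $\rho^{-1}\sum X_\omega^2F_Q$ up to an error of norm $C(\beta/\rho)^{3/2}/m\le C$. Hence

$$\Big\|\Big(\sum X_\omega^2F_Q\Big)_+\Big\|_2\le C\rho .$$

The two diagonal terms in $X_\omega^2F_Q$ are bounded below by (iii). Using both signs in $\omega$, we find that the anticommutator part of the third term has norm at most $C\rho$. Its commutator part has norm at most $C\sqrt\beta/m$, by (8). Altogether $\|S\|_2\le C\rho$.

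*The covariance of $S$ and $J$.* Integration by parts gives

$$\langle S(\varphi,\psi)\cdot J\rangle=\sum_Qe_{abc}\langle X^b_\psi X^a_\varphi X^c_{f'}F_Q\rangle .$$

Split $\varphi$ and $\psi$ as above and use (6). There are three contributions.

- The term with $\varphi_0$ equals $-2\varphi_0t_Q(\psi',f')$.
- The term with $\varphi'$ and $\psi_0$ vanishes, because its two commutators cancel.
- The last term is $e_{abc}\langle X^b_{\psi'}X^a_{\varphi'}X^c_{f'}F_Q\rangle$. With the three operators symmetrized, it is alternating in $\psi',\varphi',f'$. It then vanishes, since three linear functions on the plane are linearly dependent. The commutators produced by symmetrization are $O(\beta/m^3)$, by (8).

Moreover $\varphi_0\psi'-\psi_0\varphi'=\chi_0^2f'$, up to an affine function with $|\cdot|_*\le C/m^2$. Thus

$$-\langle S\cdot J\rangle=2\sum_Q\chi_0^2\,t_Q(f,f)+O(\beta/m)\ge2t-\tfrac32\rho .$$

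The Cauchy–Schwarz inequality now gives (11).

*Iteration.* Let the large triangle have side $nm^k$, and let $f$ be affine with unit Dirichlet energy on it. Let $T_j$ be the sum of $t_Q(f,f)$ over the cells of side $nm^j$. All these scales have stiffness at most $\rho$. By (11) and convexity,

$$T_j-T_{j+1}\ge c\,(T_j/\rho-3/4)_+^2,\qquad T_0\le3\rho .$$

Hence $T_k\le\rho$ for $k=\lceil C\rho\rceil$. At the top scale the boundary is $e_1$, so the axis 1 contributes nothing to $T_k$, and the axes 2 and 3 contribute equally. It follows that $\rho_{nm^k}\le\rho/2$.

Start from $n=1$ and apply this with $\rho=2^{-i}\beta$, $i=0,1,\dots$, for as long as $\rho\ge\delta$. The final scale satisfies $\ln n\le C\beta\sum_i2^{-i}(1+i)\le C\beta$. ∎

## 5. Defect-free Heisenberg model with weak anisotropy

In Sections 5 and 6 we put

$$K=\frac{\varepsilon^2\Lambda}{2\pi},\quad v=\frac{\Lambda}{2\pi\beta},\quad p=\lceil\Lambda^{2/5}\rceil,\quad\ell=\lceil K^{-1/2}/p\rceil,\quad L=p\ell .$$

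We assume that $v\le v_0$ and $\beta\le\Lambda^{5/4}$, where $v_0$ is a small absolute constant. We take $\varepsilon$ small, so that $1\le KL^2\le2$. The symbol $o(1)$ refers to $\varepsilon\to0$, uniformly in this range of $\beta$.

Consider $n$ disjoint squares $Q$ of a common side $l\le CL$. Let $m_Q$ be the mean spin in $Q$, and put $w_x=s_x-m_Q$ for $x\in Q$. Deleting edges increases the quadratic form in (F4). So under $\mu_{\mathbb T}$ the Laplace transform of $w$ is bounded by that of a Gaussian field with covariance $\Gamma=\beta^{-1}\bigoplus_QG_Q$ in each component, where $G_Q$ is the Neumann Green function.

The Gaussian representation of the exponential of a square then gives a bound $\det(1-2\lambda\Gamma)^{-1/2}$, with $\lambda=\eta\beta/l^2$. By (3), for unit vectors $u_Q$ and $0<\eta\le1$,

$$\mu_{\mathbb T}\Big(\exp\Big[\frac{\eta\beta}{l^2}\sum_Q\sum_{x\in Q}(u_Q\cdot w_x)^2\Big]\Big)\le e^{\eta(1+\eta)\beta vn}.\tag{12}$$

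Call a square $S$ of side $2L$ *bad in $D$* if every cluster of the bonds inside $D$ satisfies $\sum r_x\le\frac45|S|$, the sum running over its sites in $S$. This is a decreasing event.

Let $B$ have side $R=10ML$, where $M$ is an integer. Let "Bad" be the event that the central square of $B$ is bad in $B$, and put

$$A=\frac{\beta K}2\sum_{x\in B}(1+r_x^2).$$

**Proposition 3.** *There is an absolute $M$ such that $\mu_B^\tau(e^A;\mathrm{Bad})\le e^{-\beta/20}\mu_B^\tau(e^A)$ for all neutral $\tau$.*

*Proof.* Take a square $D$ of side $6ML$. Divide its central square $D^0$, of side $2ML$, into $M^2$ squares $S_j$ of side $2L$. Put

$$Y_1=\frac1{4L^2}\sum_{x\in D^0}(1-r_x^2),\qquad Y_2=\frac1{4L^2}\sum_j\sum_{x\in S_j}(s_x^3-m^3_{S_j})^2 .$$

Then $Y=Y_1+Y_2=\sum_j(1-(m_{S_j}^3)^2)$.

Let $\nu$ be the probability measure proportional to $e^{-\beta Y_1}\mu_D^{e_1}$. Its anisotropy is weaker than that in $A$. Translate $D$ within $B$ so that $S_j$ becomes central. By (F3), the probability $q$ that we wish to bound is at most $\nu(S_j\text{ bad in }D)$ for every $j$. By (F2),

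$$q^{M^2}\le\nu(\text{all }S_j\text{ bad}).$$

Under $\nu$ the cluster signs are independent and uniform. If all $S_j$ are bad, the conditional mean of $Y$ is at least $M^2/5$. Since $Y\le M^2$, the event $Y\ge M^2/10$ has conditional probability at least $1/10$. Therefore

$$q^{M^2}\le10\,e^{-\beta M^2/10}\,\frac{\mu_D^{e_1}(e^{\beta Y_2})}{\mu_D^{e_1}(e^{-\beta Y_1})}.$$

By (5) and (12), the numerator is at most $e^{C\beta+2\beta vM^2}$. By the last assertion of Proposition 1, the denominator is at least $e^{-C\beta}\mu_{\mathbb T}(e^{-\beta Y_1})$.

Apply (12) to the single square $D^0$. With probability at least $1/2$, the average of $|s_x-m_{D^0}|^2$ is at most $12v$. Conditionally on this, the direction of $m_{D^0}$ is uniform. Thus $\mu_{\mathbb T}(Y_1\le M^2/100)\ge c$, and

$$q^{M^2}\le C\exp\big[C\beta-(0.09-2v)\beta M^2\big].$$

Take $M$ large and $v_0$ small. ∎

## 6. Anisotropy induced by defects of the "random local field" type

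Now $M$ is fixed, so $KR^2\le C$. Divide $B$ into squares $Q$ of side $\ell$. Fix a small $\eta>0$, and take $v_0\le\eta^2$ sufficiently small. Obtain $B^0$ from $B$ by removing a layer of width $d\in\ell\mathbb Z$, with $\eta vR\le d\le2\eta vR$. The number $n$ of squares in $B^0$ is of order $p^2$. Define the event

$$E_a=\Big\{\sum_{x\in B^0}(w^a_x)^2>v\ell^2\sum_{Q\subset B^0}\big(1-(m^a_Q)^2\big)+\eta v|B^0|\Big\}.$$

**Lemma 2.** *For any fixed $C'$ and all sufficiently small $\varepsilon$, we have $\mu_B^\tau(E_a)\le e^{-C'\beta/v}$ for $a=1,2,3$ and all neutral $\tau$.*

*Proof.* The event depends only on $s^a$, and the factor in (5) is $e^{C\beta/\eta v}$. So it suffices to work on the torus. Let $\zeta=c\eta^2$, and let $\lambda_Q$ be the maximum of $\sum_{x\in Q}(u\cdot w_x)^2$ over unit vectors $u$.

Apply (12), with $\zeta$ in place of $\eta$, to every subfamily of the squares and every choice of the $u_Q$ from a $\zeta$-net of the sphere. A union bound gives

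$$\sum_Q(\lambda_Q-v\ell^2)_+\le C\zeta v|B^0|,\tag{13}$$

except with probability $(C/\zeta^2)^ne^{-\zeta^2\beta vn}$.

Next we use Talagrand's comparison theorem [19]. Suppose the Laplace transform of $w$ is bounded by that of a centred Gaussian vector $g$. Then, for any norm,

$$\|w\|\le C(E\|g\|+t\sigma)$$

except with probability $2e^{-t^2}$. Here $\sigma^2$ is the largest variance of a linear functional of $g$ of dual norm one.

For the norm $(\sum|w_x|^4)^{1/4}$, (3) gives $E\|g\|\le C\sqrt v\,|B^0|^{1/4}$. With Young's inequality, it also gives $\sigma^2\le C\ell/\beta$. Since $v_0$ is small,

$$\sum_{x\in B^0}|w_x|^4\le\zeta v|B^0|,\tag{14}$$

except with probability $2e^{-c\beta\sqrt{\zeta vn}}$.

Both exceptional probabilities are small enough, because $\beta v\to\infty$ and $v^{3/2}p\ge c\Lambda^{1/40}\to\infty$.

It remains to deduce the result from (13) and (14). Since $|s_x|=1$, the quantity $m_Q\cdot w_x$ equals $-\frac12|w_x|^2$ minus its mean over $Q$. Write $e_a=m_Q^am_Q+u$, where $|u|^2\le1-(m_Q^a)^2$. Then

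$$\Big(\sum_{x\in Q}(w_x^a)^2\Big)^{1/2}\le\big[(1-(m_Q^a)^2)\lambda_Q\big]^{1/2}+\frac12\Big(\sum_{x\in Q}|w_x|^4\Big)^{1/2}.$$

Squaring and summing over $Q$, we see that (13) and (14) exclude $E_a$. ∎

Put $V=\beta\sum_{x\in B}h_x\cdot s_x$ and $V'=\beta\sum_{x\in B}h_x\cdot w_x$. Their difference is bounded by $\beta\sum_Q|\sum_{x\in Q}h_x|$, whose mean is at most

$$C\beta\varepsilon Lp=o(\beta).\tag{15}$$

**Proposition 4.** *If $\eta$ is a sufficiently small absolute constant, then for every neutral $\tau$*

$$\mathbb E\,\mu_B^\tau(e^{V'};\mathrm{Bad})\le e^{-\beta/30}\mu_B^\tau(e^A),\tag{16}$$

$$\mathbb E\ln\mu_B^\tau(e^V)\ge\ln\mu_B^\tau(e^A)-\beta/100.\tag{17}$$

*Proof of (16).* Let $\Pi$ be the projection onto the plane of the fields. By (2), for $|y|\le2\beta$,

$$\ln\mathbb Ee^{y\cdot h}\le\tfrac12\varepsilon^2|y|^2(1+C\beta/\Lambda^2).$$

Since $\beta^2\varepsilon^2=\beta K/v$, it follows that

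$$\ln\mathbb Ee^{V'}\le\frac{\beta K}{2v}\sum_{x\in B}|\Pi w_x|^2+o(\beta).$$

The right side never exceeds $C\beta/v$, and the layer $B\setminus B^0$ contributes at most $C\eta\beta$. In each square,

$$\ell^2(2-|\Pi m_Q|^2)=\sum_{x\in Q}\big(1+r_x^2+|\Pi w_x|^2\big).$$

Outside $E_1\cup E_2$ we have $\sum_{B^0}|\Pi w_x|^2\le4v|B^0|$. The definition of these events therefore gives $\ln\mathbb Ee^{V'}\le A+C\eta\beta$ there. Proposition 3 and Lemma 2 now give (16).

*Proof of (17).* We use a measure-preserving variant of the change of variables in [10]. Let $\nu$ be the probability measure proportional to $e^A\mu_B^\tau$. Let $u=u_Q(s)$ be the point of an $\eta$-net of the sphere nearest to the direction of $m_Q$. We have $|s_x-u|\le|w_x|+(1-|m_Q|^2)+\eta$ and $0\le A\le C\beta$. Lemma 2 therefore gives

$$\nu\Big(\sum_{x\in B}|s_x-u|\Big)\le C\eta R^2.\tag{18}$$

Let $G$ be the Dirichlet Green function of $Q$, vanishing on its outermost sites, and put $g^a=Gh^a$ for $a=1,2$. Rotate $s_x$ first by the vector $g^2_x\,u\times e_2$ and then by $g^1_x\,u\times e_1$. Call the result $\tilde s_x$.

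For fixed values of all the $u_Q$, this map preserves the uniform measure. The logarithm of the number of such values is at most $Cp^2\ln(1/\eta)=o(\beta)$. Sum over these values and apply Jensen's inequality. With $W_0$ the exchange energy,

$$\ln\frac{\mu_B^\tau(e^V)}{\mu_B^\tau(e^A)}\ge\nu\big(V(\tilde s)-\beta W_0(\tilde s)+\beta W_0(s)-A(s)\big)-o(\beta).$$

We now average over the fields at fixed $s$.

For the exchange term, average over the overall sign of $h^1$ in $Q$, and then over that of $h^2$. Each edge costs at most $\frac12\sum_a|u\times e_a|^2(\nabla g^a)^2$. So the mean exchange cost in $Q$ is at most

$$\tfrac12\varepsilon^2\big(1+(u^3)^2\big)\operatorname{tr}G .$$

For the field term, write $g_x=g'+G(x,x)h_x$, where $g'$ is independent of $h_x$. By (2) and (3), $\mathbb E|g'|\le C\varepsilon\ell=o(1)$ and $G(x,x)\mathbb E|h|^3=o(\varepsilon^2)$. Expanding in $G(x,x)h_x$ gives

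$$\mathbb E\,h_x\cdot\tilde s_x=\varepsilon^2G(x,x)\,[2u\cdot s_x-\Pi u\cdot\Pi s_x+o(1)].$$

The bracket equals $1+(u^3)^2+O(|s_x-u|)+o(1)$.

Finally, $\varepsilon^2\operatorname{tr}G=K\ell^2(1+o(1))$ and $\varepsilon^2G(x,x)\le CK$. The net gain is therefore at least $A-C\beta K\sum_x(|s_x-u|+o(1))$. With (18), this proves (17). ∎

## 7. Phase diagram of the Heisenberg model with defects of the "random local field" type

Let $\bar s=N^{-2}\sum_xs_x^3$. Define $T_c$ as the supremum of the temperatures at which $\limsup_N\mathbb E\mu_h(\bar s^2)>0$.

**Theorem.** *There are absolute constants $c_0,C_0,\varepsilon_0>0$ such that the following hold under (2) for $\varepsilon\le\varepsilon_0$.*

*(a) If $C_0\Lambda\le\beta\le\Lambda^{5/4}$, then $\liminf_N\mathbb E\mu_h(\bar s^2)\ge1/2$.*

*(b) If $\beta\le c_0\Lambda$, then $0\le\mathbb E\mu_h(s_x^3s_y^3)\le C\exp(-|x-y|e^{-C(1+\beta)})$ for all $N$, with distances taken on the torus.*

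*Consequently*

$$\frac1{C_0\ln(1/\varepsilon)}\le T_c\le\frac1{c_0\ln(1/\varepsilon)} .$$

*Proof of (a).* Attach a translate $B_z$ of $B$ to each point $z$ of a grid of spacing $L$. Choose $k$ of these boxes at mutual distances greater than 2, and let $E$ be the event that all of them are Bad. Fix the fields outside these boxes, and let $\mu'$ be the Gibbs measure with the fields inside them removed. With $V,V',A$ now summed over the $k$ boxes,

$$f:=\ln\mu_h(E)=\ln\mu'(e^V;E)-\ln\mu'(e^V).$$

Given the 3-data outside one box, the law inside it is $\mu_B^\tau$ with $\tau$ neutral. The weights and events of the other boxes depend only on these data. Applying (16) to one box at a time, and using (15) and Jensen's inequality, we get

$$\mathbb E\ln\mu'(e^V;E)\le\ln\mu'(e^A)-k\beta\big(1/30-o(1)\big).$$

Inequality (17) extends to mixtures of boundary conditions, by Jensen's inequality for the mixture weighted by $\mu_B^\tau(e^A)$. Applying it to one box at a time gives

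$$\mathbb E\ln\mu'(e^V)\ge\ln\mu'(e^A)-k\beta/100 .$$

Hence $\mathbb Ef\le-k\beta/50$.

Changing $h_x$ to $h_x'$ changes $f/\beta$ by at most $2|h_x-h'_x|$. Reveal the $kR^2$ fields one by one. By (2), each martingale difference $d_x$ of $f/\beta$ has conditional moment $\mathbb Ee^{\sqrt\Lambda d_x}\le e^{C\Lambda\varepsilon^2}$. Since $f\le0$, $\sqrt\Lambda\le\beta$ and $\Lambda\varepsilon^2R^2\le C$,

$$\mathbb E\mu_h(E)\le\mathbb Ee^{\sqrt\Lambda f/\beta}\le\exp\big[-k(\sqrt\Lambda/50-C)\big].$$

Every set of grid points contains a fixed fraction whose boxes are separated as above. So any $j$ grid points are all Bad with averaged probability at most $\delta_\varepsilon^{\,j}$, where $\delta_\varepsilon\to0$. By the Peierls argument, any two grid points are joined by a nearest-neighbour path of good points with probability $1-o(1)$, uniformly in $N$.

The central squares of neighbouring points overlap in half their area. If both are good, each has a cluster containing more than $4/5$ of its sites, and the two clusters intersect. Finally,

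$$\mu_h(s_x^3s_y^3)=\mu_h(r_xr_y;\,x\leftrightarrow y).\tag{19}$$

Summing over pairs of disjoint central squares gives $\liminf_N\mathbb E\mu_h(\bar s^2)\ge16/25-o(1)$.

*Proof of (b).* We use two results of [5] (Eq. (3.4), Proposition 3.3 and Lemma 2.1 there).

First, consider an annulus of eight squares of side $n$, with both boundaries pinned along the axis of the bonds. Let $f$ equal 1 on the inner boundary and 0 on the outer one. The probability of an open crossing is at most twice the stiffness $-\partial_t^2\ln Z$ of the boundary twist $tf$. This stiffness can only increase when further sites are pinned and twisted by $tf$.

Second, pinning further sites along the axis of the bonds increases the probability of every increasing event of the bonds.

Take $f$ affine on the 16 triangles of the annulus, and pin their sides. The crossing probability is then at most $32\rho_n$. In the defect-free model with free boundary, any $j$ disjoint annuli are all crossed with probability at most $(32\rho_n)^j$.

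By Proposition 2 we may choose $n\le e^{C(1+\beta)}$ with $\rho_n$ as small as the Peierls argument requires. For $R=kn$, an open path from a square of side $R$ to the outside of the concentric square of side $3R$ then has probability at most $Ce^{-k}$.

By Proposition 1, this probability is at most $Ce^{C\beta-k}$ under any neutral condition on the concentric box of side $9R$. Choose $k$ of order $1+\beta$ to make it smaller than a prescribed absolute constant $\delta$.

If $\beta\sum|h_x|\le1$ in the box, the fields change this probability by at most a factor $e^2$. The opposite event has probability at most $C\beta R^2\varepsilon$, which is less than $\delta$ when $\beta\le c_0\Lambda$. So $j$ separated boxes are all crossed with averaged probability at most $(9\delta)^j$. A second Peierls argument and (19) prove (b). ∎

## 8. Conclusions

1. Weak coplanar random fields induce long-range order in the two-dimensional Heisenberg model, and the critical temperature has the exact order $1/\ln(1/\varepsilon)$. No upper limit on the defect concentration is needed when the individual fields are weak enough to satisfy (2).

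2. The anisotropy constant $K=\varepsilon^2\Lambda/2\pi$ of [8] is the one that appears in both bounds of Proposition 4.

3. Part (b) uses only that the independent fields lie in a plane and have $\mathbb E|h|\le C\varepsilon$. It therefore also covers collinear fields. It shows that the Berezinskii–Kosterlitz–Thouless phase predicted for them in [8] cannot exist above $C/\ln(1/\varepsilon)$.

4. The coefficient $2\pi$ in the estimate (1) for $T_c$ is not proved. Part (a) does not treat temperatures below $\Lambda^{-5/4}$, or dilute defects with fields too strong for (2).
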